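\documentclass[leqno,11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BT}{\mathbb T}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}\newcommand{\CR}{\mathcal R}
\newcommand{\fka}{\mathfrak a}\newcommand{\fkg}{\mathfrak g}\newcommand{\fkl}{\mathfrak l}
\newcommand{\fkq}{\mathfrak q}\newcommand{\fkS}{\mathfrak S}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\inv}{\mathrm{inv}}\newcommand{\gr}{\mathrm{gr}}
\newcommand{\corank}{\mathrm{corank}}\newcommand{\Nm}{\mathbf N}

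\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{The cotorsion conjectures of Mazur and Harris\\ in congruence families of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an arbitrary number field $K$, we prove that the Selmer group over the cyclotomic $\BZ_5$-extension has the corank predicted by Mazur and Schneider for $100\%$ of the elliptic curves over $K$ with a point of order $5$. There are similar results for $p=3$ and $p=7$. We also prove Harris's conjecture on the Selmer group over $K(E[p^\infty])$ for $100\%$ of the elliptic curves with full level $p$ structure over any number field containing $\mu_p$, for $p=3$ and $p=5$. No hypothesis is made on ranks or on $\mu$-invariants. The proof uses a reciprocity law at the bad primes that split far up the cyclotomic tower.
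\end{abstract}

\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, let $p$ be an odd prime, and let $K_\infty/K$ be the cyclotomic $\BZ_p$-extension. Let $\delta(E/K)$ be the sum of the degrees $[K_v:\BQ_p]$ over the primes $v\mid p$ at which $E$ has potentially supersingular reduction. For $\CK=K_\infty$ and for $\CK=K(E[p^\infty])$ it is conjectured that
\begin{equation}\label{conj}
\corank_{\BZ_p[[\Gal(\CK/K)]]}\ \Sel_{p^\infty}(E/\CK)=\delta(E/K).
\end{equation}
For $\CK=K_\infty$ and good ordinary reduction this is Mazur's conjecture \cite{Ma}, which implies that $E(K_\infty)$ is finitely generated; the general form goes back to Schneider (see \cite[\S1]{Gr}). For the division tower it is the conjecture of Harris \cite{Ha}, as formulated by Coates and Howson \cite{CH}.

Mazur's conjecture is a theorem of Kato and Rohrlich \cite{Ka,Ro} when $E$ is defined over $\BQ$ and $K/\BQ$ is abelian. Over a general number field no Euler system is available, and we know of two methods. The first is Mazur's control theorem, which applies when $\Sel_{p^\infty}(E/K)$ is finite. Descent in families of twists produces many such curves for $p=2$ and $p=3$ \cite{MR,BKLS}, but this cannot reach a curve of positive rank. The second is to transport the statement `cotorsion with $\mu=0$' along congruences \cite{GV} or up $p$-extensions \cite{HM}. The cases of Harris's conjecture in \cite{CH} rest on the same statement. However, the recent theorems on the vanishing of $\mu$ \cite{GZ,HY,LY} concern curves over $\BQ$, and over larger fields $\mu$ can be positive throughout an isogeny class \cite{Dr}.

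In this paper we prove \eqref{conj} for almost all members of certain universal families of elliptic curves, over any number field and without knowing $\mu$. Each family is parameterized by a modular curve isomorphic to an open subset of $\BP^1_K$. The term `$100\%$' refers to its $K$-points ordered by height.

\begin{thm}\label{thm Mazur}
Let $K$ be a number field. Consider one of the following families of elliptic curves over $K$:
\begin{itemize}
\item[\rm (a)] $p=3$, and the curves with a symplectic isomorphism $E[3]\cong E_0[3]$, where $E_0/K$ is fixed and the image of Galois on $E_0[3]$ normalizes a split Cartan subgroup (for example, $E_0[3]\cong\BZ/3\BZ\oplus\mu_3$);
\item[\rm (b)] $p=5$, and the curves with a point of order $5$;
\item[\rm (c)] $p=7$, $K\supset\BQ(\mu_7)^+$, and the curves with a point of order $7$.
\end{itemize}
Then \eqref{conj} holds with $\CK=K_\infty$ for $100\%$ of the family.
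\end{thm}

\begin{cor}\label{cor MW}
In each of these families, $E(K_\infty)$ is finitely generated for $100\%$ of the curves with good ordinary reduction at the primes above $p$. These curves have infinitely many $j$-invariants.
\end{cor}

We also treat the division tower:

\begin{thm}\label{thm Harris}
Let $p=3$ or $5$ and let $K$ be a number field containing $\mu_p$. Then \eqref{conj} holds with $\CK=K(E[p^\infty])$ for $100\%$ of the elliptic curves over $K$ with a full level $p$ structure.
\end{thm}

Theorem \ref{thm Harris} is not a formal consequence of its cyclotomic counterpart: for an open subgroup of $\SL_2(\BZ_p)$, an Iwasawa module with finite coinvariants need not be torsion \cite{BH}.

These theorems fall short of the full conjectures. They apply only to the primes and families listed, and they do not decide \eqref{conj} for any particular curve. The families are limited by the requirement that the cusps have degree at most two over $K$ (Hypothesis $\diamondsuit$ in \ref{families}). This excludes curves with surjective mod $p$ representation, for which we would need to control the large prime factors of binary forms of degree $4$ or $12$.

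Both theorems are special cases of Theorem \ref{main thm}. The members of a family share a residual representation, and so, up to finitely many choices at $p$, a residual Selmer group over $\BF_p((X))$. Its dimension $s$ is unknown, but it does not vary. The proof has three ingredients:
\begin{itemize}
\item If \eqref{conj} fails, then a certain $s\times s$ matrix is nearly singular for the $X$-adic absolute value (see \ref{reciprocity}). The matrix is a sum over the bad primes of $E$, and a prime that splits in exactly $n$ layers of $K_\infty$ enters with a pole of order $p^n$.
\item A bounded number of primes with random Frobenius elements destroy this near-singularity with high probability, whatever the other terms are (see \ref{random}). For the division tower the matrix has entries in the enveloping algebra of $\mathfrak{sl}_2$, and this step needs a lemma about its division ring (see \ref{enveloping}).
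\item For almost all curves of height about $B$, the bad primes with $p^n\gg\log\log B$ are small compared with $B$, so their Frobenius elements can be controlled (see \ref{factors}). The remaining primes have poles of lower order and can be ignored.
\end{itemize}
The use of level-raising primes, chosen by Chebotarev's theorem, to cut down a Selmer group comes from Bertolini and Darmon \cite{BD} and W.~Zhang \cite{Zh}; compare also \cite{MR}. Here the level is raised by moving in the family. The matrix is the polar part of a Bockstein pairing of the kind studied by Nekov\'a\v r \cite{Ne}.

\section{Notation and preliminary results}

\subsection{Fields and Galois groups}
For a field $F$ we write $G_F$ for its absolute Galois group. For a finite set $\Sigma$ of places of $K$, $G_\Sigma$ is the Galois group of the maximal extension unramified outside $\Sigma$. Let $K_n$ be the $n$th layer of $K_\infty$, let $\Gamma=\Gal(K_\infty/K)$, and let $\kappa:G_K\to\Gamma$ be the projection. The {\it depth} of a prime $\fkl\nmid p$ is the integer $n$ such that $\kappa(\mathrm{Frob}_\fkl)$ generates $\Gamma^{p^n}$.

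\subsection{Iwasawa algebras}
Fix a generator $\gamma$ of $\Gamma$ and put
$$
X=\gamma-1,\quad \Lambda=\BZ_p[[X]],\quad \Lambda'=\Lambda[1/X],\quad \Omega=\BF_p[[X]],\quad \CF=\BF_p((X)).
$$
The group $G_K$ acts on these rings through multiplication by $\kappa$. Let $\iota$ be the involution $\gamma\mapsto\gamma^{-1}$. Then $\Omega$ is free of rank two over the discrete valuation ring $\Omega_0$ of $\iota$-invariants. For a matrix $a$ over $\CF$ we put $a^*={}^ta^\iota$, and we call $a$ Hermitian if $a^*=a$.

We write $|\cdot|$ for an $X$-adic absolute value. The norm $\|\cdot\|$ of a matrix or polynomial is the largest absolute value of its coefficients. If $\fkl$ has depth $n$, then $|\kappa(\mathrm{Frob}_\fkl)-1|=|X|^{p^n}$ in $\CF$.

\subsection{The families and Hypothesis $\diamondsuit$}\label{families}
We consider a modular curve $Y/K$ and an $\BF_p[G_K]$-module $M$ of one of two types.
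\begin{itemize}
\item[(I)] $p\in\{3,5\}$, $M=E_0[p]$ for some $E_0/K$, and $Y$ classifies elliptic curves with a symplectic isomorphism $E[p]\cong M$.
\item[(II)] $p\in\{5,7\}$, $M=\BF_p\oplus\mu_p$, and $Y$ classifies elliptic curves with a point of order $p$.
\end{itemize}
In both cases $M$ has a perfect alternating pairing $\langle\,,\,\rangle$ with values in $\mu_p$. When we write matrices we identify $\mu_p$ with $\BF_p$ and $M$ with $\BF_p^2$.

The curve $Y$ is a fine moduli space and its compactification is $\BP^1_K$. Choose a coordinate $t$ for which the cusps are algebraic integers, and let $E_t$ be the curve at $t$. Let $\CC\subset\overline K$ be a set of representatives for the Galois orbits of cusps, and put $K_c=K(c)$. We assume throughout:
\medskip

\noindent{\it Hypothesis $\diamondsuit$}
\begin{itemize}
\item $[K_c:K]\leq 2$ for all $c\in\CC$.
\end{itemize}

To a cusp $c$ we attach a line $\BF_pe_c\subset M$. In type (I) the fibre at $c$ is a N\'eron $p$-gon, and the line is the $p$-torsion of its identity component; every line arises from some cusp. In type (II) the line is $\mu_p$ for the cusps of width $p$, which are rational, and $\BF_p$ for those of width $1$, which are defined over $\BQ(\mu_p)^+$. The group $G_{K_c}$ preserves the line and acts on $M/\BF_pe_c$ by a character $\epsilon_c$ with values in $\{\pm1\}$. Let
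$$
N_c\in\mathrm{End}(M),\qquad N_c(w)=\langle w,e_c\rangle e_c.
$$
The image of $G_K$ in $\mathrm{Aut}(M)$ has order prime to $p$. In type (I) this follows from $\diamondsuit$, since an element of order $p$ moves some line in an orbit of length $p$.

\subsection{Contact primes and the lattice $T$}
Fix a finite set $\Sigma_0$ of places of $K$ containing those above $p\infty$ and those at which $M$ ramifies. We take it so large that the universal curve extends to a generalized elliptic curve with level structure over $\BP^1_{\CO_{K,\Sigma_0}}$, with \'etale cuspidal divisor \cite{DR}.

A {\it contact prime} is a pair $(c,\fkq)$, usually written $\fkq$, where $c\in\CC$ and $\fkq$ is a prime of $K_c$ of degree one over a prime $\fkl\notin\Sigma_0$ of $K$. Its depth is that of $\fkl$. We fix a decomposition group at $\fkq$ in $G_{K_c}$, a Frobenius element $\varphi_\fkq$ in it, and a lift $\tau_\fkq$ of a generator of tame inertia. We call $\fkq$ {\it active} if $\epsilon_c(\varphi_\fkq)=1$. We say that $t\in K$ {\it meets} $\fkq$ if $\ord_\fkq(t-c)>0$. The bad primes of $E_t$ outside $\Sigma_0$ correspond bijectively to the contact primes that $t$ meets. At such a prime the reduction is multiplicative, and the valuation of the Tate period is $\ord_\fkq(t-c)$ times the width of $c$.

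Let $\CO=\BZ_p$ and $\pi=p$ in type (I), and let $\CO=\BZ_p[\pi]$ with $\pi^2=p$ in type (II).

\begin{lem}\label{lattice}
There is a $G_K$-stable $\CO$-lattice $T\subset V_pE_t\otimes\CO$ with an isomorphism $T/\pi T\cong M$ having the following property. If $t$ meets $\fkq$, then $\tau_\fkq$ acts on $T/\pi^2T$ as $1+\pi mN_c$ with $m\in\BF_p$, and $m\neq0$ if $\ord_\fkq(t-c)=1$.
\end{lem}

\begin{proof}
By Tate's uniformization, $\tau_\fkq$ acts on $T_pE_t$ by $w\mapsto w+\nu\langle w,e\rangle e$, where $e$ spans the toric line and $\nu$ is a unit times the valuation of the Tate period. This settles type (I), with $T=T_pE_t$.

In type (II), let $e_1,e_2$ be a basis of $T_pE_t$ with $e_1$ lifting the given point, and let $T=\CO e_1\oplus\CO\pi e_2$. A Galois element with matrix $\left(\begin{smallmatrix}\alpha&\beta\\ p\beta'&\alpha'\end{smallmatrix}\right)$ on $T_pE_t$ has matrix $\left(\begin{smallmatrix}\alpha&\pi\beta\\ \pi\beta'&\alpha'\end{smallmatrix}\right)$ on $T$. Hence $T/\pi T\cong\BF_p\oplus\mu_p$. At a cusp of width $1$ we have $e\in\BZ_pe_1+pT_pE_t$, so for $\tau_\fkq$ the entry $\beta$ is a unit times $\nu$ and $p\mid\beta'$. At a cusp of width $p$ the vectors $e_1,e$ are a basis and $p\mid\nu$, so $\beta'$ is a unit times $\nu/p$ and $p\mid\beta$. In both cases $\alpha\equiv\alpha'\equiv1\pmod p$.
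\end{proof}

\subsection{The two towers}
We treat two cases in parallel.
\begin{itemize}
\item[(cyc)] $\CK=K_\infty$.
\item[(div)] The family has type (I), $G_K$ acts trivially on $M$, and $\CK=K(E_t[p^\infty])$.
\end{itemize}
We discard the finitely many $t\in Y(K)$ for which $E=E_t$ has complex multiplication. By Serre's theorem \cite{Se} the image of $G_{K_\infty}$ is then open in $\SL_2(\BZ_p)$. Let $G=\Gal(\CK/K)$, and let $\Sigma$ be the union of $\Sigma_0$ and the bad primes of $E$. The compact Selmer group is
$$
\fkS(E/\CK)=\varprojlim_{F,\,k}\Sel_{p^k}(E/F)\subset H^1(G_\Sigma,T_pE\otimes\BZ_p[[G]]),
$$
where $F$ runs over the finite extensions of $K$ in $\CK$. We recall two standard facts.

\begin{prop}\label{standard}\hfill
\begin{itemize}
\item[\rm (i)] If $\fkS(E/\CK)=0$, then \eqref{conj} holds.
\item[\rm (ii)] For each $v\mid p$ there is a non-zero torsion-free $G_{K_v}$-quotient $(T_pE)_v^-$ of $T_pE$ such that $\fkS(E/\CK)$ maps to zero in $H^1(K_v,(T_pE)_v^-\otimes\BZ_p[[G]])$.
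\end{itemize}
\end{prop}

\begin{proof}
The completions of $\CK$ above $p$ are deeply ramified. So by \cite[\S4]{CG} the Kummer image there is the image of $H^1$ of a divisible submodule $C_v\subset E[p^\infty]$. Here $C_v=E[p^\infty]$ if $v$ is potentially supersingular, and $C_v$ has corank one otherwise. Local duality gives (ii), with $(T_pE)_v^-=\mathrm{Hom}(C_v,\mu_{p^\infty})$.

If $\fkS(E/\CK)=0$, the Cassels--Poitou--Tate sequence shows that the global $H^2$ of $E[p^\infty]$ over $\CK$ vanishes and that the localization map defining the Selmer group is onto. By the Euler characteristic formulas (see \cite{Gr} for $K_\infty$ and \cite{CH,OV} for the division tower), the source of this map has corank $[K:\BQ]$ and its target has corank $[K:\BQ]-\delta(E/K)$. This gives (i).
\end{proof}

Let $T_v^-$ be the corresponding torsion-free quotient of $T$, and let $M_v^-=T_v^-/\pi T_v^-$. The kernel $M_v^+$ of $M\to M_v^-$ has dimension at most one, so it is isotropic.

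\subsection{Coefficient rings}\label{coefficients}
In case (cyc) put $\CR=\CO$, $\BT=T$, and $U=\BF_p$.

In case (div) let $H$ be the kernel of $\SL_2(\BZ_p)\to\SL_2(\BF_p)$. In a basis of $T$ lifting that of $M$, $G_K$ acts through $1+pM_2(\BZ_p)=H\times(1+p\BZ_p)$. The projection to $H$, together with $\kappa$, identifies $G$ with an open subgroup of $H\times\Gamma$. Put $\CR=\BZ_p[[H]]$ and $\BT=T\otimes\CR$, with $G_K$ acting diagonally, by left multiplication on $\CR$. Let $U$ be the enveloping algebra of $\fkg=\mathfrak{sl}_2(\BF_p)$, and for $N\in\fkg$ put
$$
\Delta(N)=N\otimes1+1\otimes N\in\mathrm{End}(M)\otimes U=M_2(U).
$$

In both cases let $\fka$ be the maximal ideal of $\CR$ and let $\gr^j=\fka^j/\fka^{j+1}$. Let $\CD$ be the division ring of fractions of $U$. As the characteristic is $p$, $\CD$ has finite dimension over its centre $Z$.

\begin{lem}\label{graded}
There are embeddings $\gr^j\hookrightarrow U$ with the following property. If $t$ meets $\fkq$, the map $M\otimes\gr^j\to M\otimes\gr^{j+1}$ induced by $\tau_\fkq-1$ on $\fka^j\BT/\fka^{j+2}\BT$ is $mN_c$ in case {\rm(cyc)} and $m\Delta(N_c)$ in case {\rm(div)}, with $m$ as in Lemma \ref{lattice}.
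\end{lem}

\begin{proof}
In case (cyc) send $\pi$ to $1$. In case (div), $H$ is uniform of dimension three, so $\bigoplus\gr^j$ has the Hilbert series of a polynomial ring in four variables \cite[Chap.~7]{DDMS}. It is generated by the class $\pi$ of $p$ and the classes $[N]$ of the elements $g-1$, where $g\in H$ and $g\equiv1+pN\pmod{p^2}$. The commutator of two such elements of $H$ is the $p$th power of an element $g\equiv1+p[N,N']$, and $g^p-1\equiv p(g-1)\pmod{\fka^3}$ since $p\geq3$. Therefore
$$
[N][N']-[N'][N]=\pi\,[[N,N']].
$$
Comparing Hilbert series, $\bigoplus\gr^j$ is the Rees algebra of $U$, and $\pi\mapsto1$ embeds each $\gr^j$ in $U$. Finally $\tau_\fkq-1$ induces $m(N_c\otimes\pi+1\otimes[N_c])$.
\end{proof}

\section{A reciprocity law}

\subsection{The residual Selmer group}\label{residual}
Let $A$ be a finite Galois module of $p$-power order. Cohomology with coefficients in $A\otimes\Lambda'$ means that of $A\otimes\Lambda$ with $X$ inverted. For every finite place $v$ there is $g\in G_{K_v}$ acting trivially on $A$ with $\kappa(g)\neq1$, and $g-1$ is invertible on $A\otimes\Lambda'$. It follows that:
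\begin{itemize}
\item $H^0(K_v,A\otimes\Lambda')=0$, and the $X$-power torsion of $H^1(K_v,A\otimes\Lambda)$ is the finite group $H^0(K_v,A\otimes\Lambda'/\Lambda)$;
\item $H^1(K_v,A\otimes\Lambda')=0$ for $v\nmid p$, by local duality and the Euler characteristic formula;
\item the $X$-power torsion of $H^1(G_\Sigma,A\otimes\Lambda)$ is $H^0(K,A\otimes\Lambda'/\Lambda)\cong H^0(K_\infty,A)$.
\end{itemize}
If $A$ is a $G_\Sigma$-module with given $G_{K_v}$-quotients $A_v^-$ for $v\mid p$, put
$$
\Sel(A)=\ker\Big\{H^1(G_\Sigma,A\otimes\Lambda')\to\prod_{v\mid p}H^1(K_v,A_v^-\otimes\Lambda')\Big\}.
$$
By the first point, $\Sel$ is left exact on short exact sequences that induce short exact sequences of the quotients $A_v^-$. By the second, it does not change when $\Sigma$ is enlarged.

Thus the finite-dimensional $\CF$-space $\Sel(M)$ depends on $t$ only through $(M_v^-)_{v\mid p}$. There are finitely many possibilities for this collection. {\it We fix one, and consider only the $t$ that give rise to it.} Choose cocycles
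$$
x_1,\dots,x_s:G_{\Sigma_0}\to M\otimes\Omega
$$
representing a basis of $\Sel(M)$. Choose $C$ such that $X^C$ kills $H^0(K_v,M'\otimes\CF/\Omega)$ for all finite $v\in\Sigma_0$ and all $G_{K_v}$-quotients $M'$ of $M$. None of these choices depends on $t$.

\subsection{Frobenius matrices}
For $c\in\CC$ and $g\in G_{K_c}$ we define a matrix $a_c(g)$ and a quadratic map $Q_c$ with values in $M_s(\Omega\otimes U)$ by
$$
\begin{array}{lll}
\text{(cyc)}& a_c(g)=(\langle x_i(g),e_c\rangle)_i\in M_{1\times s}(\Omega),& Q_c(a)=a^*a;\\[3pt]
\text{(div)}& a_c(g)=(x_i(g))_i\in M_{2\times s}(\Omega),& Q_c(a)=a^*J\Delta(N_c)a.
\end{array}
$$
Here $J$ is defined by $\langle w,w'\rangle={}^tw'Jw$. For a contact prime put $a(\fkq)=a_c(\varphi_\fkq)$.

The function $a_c$ is a cocycle for the character $\epsilon_c\kappa$. Its restriction to $\ker(\epsilon_c\kappa)$ is a homomorphism, whose image we denote by $\CA_c$. Conjugation by $g$ acts on $\CA_c$ as $\epsilon_c\kappa(g)$, and $\kappa(G_{K_c})=\Gamma$. So $\CA_c$ is an $\Omega$-module, free of finite rank. We give it the Haar probability measure. Note that $Q_c(a)$ is unchanged when $a$ is multiplied by an element of $\pm\Gamma$.

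\begin{lem}\label{span}
If $\xi\in\CF^s$ satisfies $a\xi=0$ for all $c\in\CC$ and all $a\in\CA_c$, then $\xi=0$.
\end{lem}

\begin{proof}
Let $K'/K$ be a finite Galois extension that trivializes $M$ and contains every $K_c$, and let $x=\sum\xi_ix_i$. The span of $x(G_{K'K_\infty})$ is a $G_K$-stable subspace of $M\otimes\CF$ contained in $\CF e_c$ for all $c\in\CC$. These lines and their conjugates are not all equal, so the span is zero. Thus $x$ is inflated from $\Gal(K'K_\infty/K)$. This group has a central element acting on $M\otimes\CF$ by a scalar other than $1$, so $x$ is a coboundary and $\xi=0$.
\end{proof}

\subsection{The reciprocity law}\label{reciprocity}

\begin{prop}\label{rec prop}
Suppose $\fkS(E_t/\CK)\neq0$, and let $p^{n-1}\geq2C$. Then there is $\xi\in\CD((X))^s$ with $\|\xi\|=1$ and
$$
\Big\|\sum_{\fkq}m_\fkq\,\frac{\kappa(\varphi_\fkq)+1}{\kappa(\varphi_\fkq)-1}\,Q_c(a(\fkq))\,\xi\Big\|\leq|X|^{-p^{n-1}}.
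$$
The sum is over the active contact primes of depth at least $n$ that $t$ meets. The $m_\fkq$ lie in $\BF_p$, and $m_\fkq\neq0$ if $\ord_\fkq(t-c)=1$.
\end{prop}

\begin{proof}
{\it Step 1: the leading term.} The group $\fkS(E_t/\CK)$ embeds in
$$
H^1(G_\Sigma,\BT\widehat\otimes\Lambda)=\varprojlim_jH^1(G_\Sigma,\BT/\fka^j\BT\otimes\Lambda).
$$
In case (cyc) this is because $H^1(G_\Sigma,T_pE_t\otimes\Lambda)$ has no $p$-torsion, so that we may change the lattice. In case (div) it is because $\BZ_p[[G]]$ is a direct summand of $\CR\widehat\otimes\Lambda$. The $X$-power torsion subgroups on the right have inverse limit $H^0(K_\infty,\BT)$, which is zero since $G_{K_\infty}$ has open image in $\SL_2(\BZ_p)$. By Proposition \ref{standard}(ii), a non-zero element of $\fkS(E_t/\CK)$ therefore has non-zero image in $\Sel(\BT/\fka^{j+1}\BT)$ for some $j\geq0$. Take $j$ minimal and consider
$$
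0\to A'\to A\to A''\to0,\qquad A=\fka^j\BT/\fka^{j+2}\BT,
$$
where $A'=M\otimes\gr^{j+1}$ and $A''=M\otimes\gr^j$. By left exactness we get a class in $\Sel(A)$ with non-zero image in $\Sel(A'')=\Sel(M)\otimes\gr^j$. After multiplying by a power of $X$, we can represent it by a cocycle $x:G_\Sigma\to A\otimes\Lambda'$ whose image in $A''\otimes\Lambda'$ is exactly
$$
x''=\sum_ix_i\xi_i,\qquad\xi=(\xi_i)\in(\Omega\otimes\gr^j)^s,\quad\|\xi\|=1.
$$

{\it Step 2: the polar class.} Since $x''$ is integral, the reduction of $x$ modulo $A\otimes\Lambda$ is a cocycle $z$ with values in $A'\otimes\CF/\Omega$. Let $y=x_k^\iota$ for some $k$; this is a cocycle for the twist of $M$ by $\kappa^{-1}$. Then $z\cup y\in H^2(G_\Sigma,\gr^{j+1}\otimes\CF/\Omega\otimes\mu_p)$, where Galois now acts only on $\mu_p$. By class field theory,
\begin{equation}\label{sum inv}
\sum_{v\in\Sigma}\inv_v(z\cup y)=0\quad\text{in }\gr^{j+1}\otimes\CF/\Omega.
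\end{equation}
The archimedean terms vanish as $p$ is odd.

{\it Step 3: primes above $p$.} Let $v\mid p$. The image of $x|_{G_{K_v}}$ in $A_v^-\otimes\Lambda'$ is the coboundary of some $b$. The image $b''$ of $b$ in $(A'')_v^-\otimes\CF$ has integral coboundary, so $X^Cb''$ is integral. Thus $X^Cb$ is the sum of an integral element and an element of $(A')_v^-\otimes\CF$. It follows that $X^Cz$ dies in $H^1(K_v,(A')_v^-\otimes\CF/\Omega)$, and so comes from $M_v^+$. Also $X^Cy$ comes from $M_v^+$, since the image of $x_k$ in $H^1(K_v,M_v^-\otimes\Omega)$ is torsion. As $M_v^+$ is isotropic, $X^{2C}$ kills the term at $v$.

{\it Step 4: shallow primes.} If $v\in\Sigma_0$ is finite and prime to $p$, then $X^C$ kills the localization of $y$. If $\fkl\notin\Sigma_0$, then $y$ is unramified at $\fkl$, and its localization lies in the Frobenius coinvariants of $M\otimes\Omega^\iota$. Since Frobenius has order prime to $p$ on $M$, these are killed by $\kappa(\mathrm{Frob}_\fkl)-1$. So $X^{p^{n-1}}$ kills all the terms of \eqref{sum inv} except those at contact primes of depth at least $n$.

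{\it Step 5: deep primes.} Let $t$ meet $\fkq$, and write $\varphi=\varphi_\fkq$ and $\tau=\tau_\fkq$. On the decomposition group, $x$ is the coboundary of some $b\in A\otimes\Lambda'$. If $b''$ is its image in $A''\otimes\CF$, then $x''(\varphi)=(\varphi-1)b''$. By Lemma \ref{graded}, $z(\tau)$ is $mN_cb''$ in case (cyc) and $m\Delta(N_c)b''$ in case (div). Since $y$ is unramified, the local invariant is $\langle z(\tau),y(\varphi)\rangle$ up to a factor in $\BF_p^\times$ that depends only on $\tau$.

In case (cyc) we have $\langle b'',e_c\rangle=a(\fkq)\xi/(\epsilon_c\kappa(\varphi)-1)$. In case (div) we have $\epsilon_c=1$ and $b''=a(\fkq)\xi/(\kappa(\varphi)-1)$. In both cases the invariants for $k=1,\dots,s$ form the vector
$$
\frac{2m_\fkq}{\epsilon_c\kappa(\varphi)-1}\,Q_c(a(\fkq))\,\xi
$$
modulo integral vectors, where $m_\fkq\in\BF_p^\times m$. This is integral if $\fkq$ is not active. If $\fkq$ is active, we use $2/(\kappa(\varphi)-1)=(\kappa(\varphi)+1)/(\kappa(\varphi)-1)-1$. The proposition now follows from \eqref{sum inv}.
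\end{proof}

In particular $\fkS(E_t/\CK)=0$ if $s=0$. From now on we assume $s\geq1$.

\section{Rank-lowering}

\subsection{A lemma on the enveloping algebra}\label{enveloping}
This subsection concerns case (div) only.

\begin{lem}\label{sl2}
Let $W\in M_2(\CD)$ be non-zero. Then $W\Delta(N_c)$ is not nilpotent for some cusp $c$.
\end{lem}

\begin{proof}
Each $\Delta(N_c)$ is conjugate to a triangular matrix with non-zero diagonal entries, so it is invertible. We may therefore assume that $W$ has rank one, say $W=xy$ with $x$ a column and $y$ a row. Then $W\Delta(N_c)$ is nilpotent only if $y\Delta(N_c)x=0$. The $N_c$ span $\fkg$, so it suffices to derive a contradiction from $y\Delta(\fkg)x=0$.

Let $e,f,h$ be the standard basis of $\fkg$. The degree on $U$ extends to $\CD$. Symbols are homogeneous elements of $\BF_p(e,f,h)$, and the commutator induces the Poisson bracket $\{\,,\,\}$. Applying the Weyl element and rescaling, we may assume $x={}^t(1,\alpha)$ with $\deg\alpha\leq0$. Since $\Delta(f)x={}^t(f,1+f\alpha)$, the second entry of $y$ is non-zero, and we may take $y=(-\beta,1)$. The equations become
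$$
e\alpha-\beta e=\beta\alpha,\qquad f\alpha-\beta f=-1,\qquad h\alpha-\beta h=\alpha+\beta.
$$
By the second, $\beta-\alpha=([f,\alpha]+1)f^{-1}$ has degree at most $-1$. Let $\sigma$ be its symbol in degree $-1$, and let $\theta$ be the symbol of $\alpha$ in degree $0$. Then
$$
\{e,\theta\}=\theta^2+\sigma e,\qquad\{f,\theta\}=-1+\sigma f,\qquad\{h,\theta\}=2\theta+\sigma h.
$$
The Jacobi identities for the pairs $(e,f)$, $(h,e)$, $(f,h)$ applied to $\theta$ give
\begin{align*}
\{e,\sigma\}f-\{f,\sigma\}e+\sigma(h-2\theta f)&=0,\\
\{h,\sigma\}e-\{e,\sigma\}h+2\sigma\theta h&=0,\\
\{f,\sigma\}h-\{h,\sigma\}f+4\sigma f&=0.
\end{align*}
Multiplying these by $h$, $f$, $e$ and adding, we get $\sigma(h^2+4ef)=0$. So $\sigma=0$. Since $h^2+4ef$ is Poisson central,
$$
0=\{h^2+4ef,\theta\}=4(f\theta^2+h\theta-e).
$$
This is impossible, as $h^2+4ef$ is not a square in $\BF_p(e,f,h)$.
\end{proof}

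\subsection{A determinant estimate}
Let $\CM\subset M_s(\CF\otimes U)$ be the $\CF$-span of the matrices $Q_c(a)$ with $c\in\CC$ and $a\in\CA_c$. It has finite dimension $r$. Fix a basis of $\CM$ in which all these matrices have integral coordinates, and use it to define the norm of a polynomial function on $\CM$. By the determinant of a square matrix over $\CD((X))$ we mean that of the $Z((X))$-linear map it defines on column vectors. In this section implied constants depend only on the modules $\CA_c$ and the chosen basis.

\begin{lem}\label{det lem}
Let $W\in M_s(\CD((X)))$, and in case {\rm(cyc)} suppose that $W$ is Hermitian. Let $P_W$ be the polynomial $S\mapsto\det(1+WS)$ on $\CM$. Then $\|W\|\ll\|P_W\|$.
\end{lem}

\begin{proof}
Note that $\|P_W\|\geq1$. In case (cyc), Lemma \ref{span} gives an invertible matrix $a$ whose rows $a_i$ lie in $\bigcup\CA_c$. Put $W'=aWa^*$. The coefficients of the polynomial $P_W(\sum\theta_ia_i^*a_i)$ in the $\theta_i$ are the principal minors of $W'$. Hence $W'_{ii}$ and $W'_{ii}W'_{kk}-W'_{ik}W'_{ki}$ are $O(\|P_W\|)$. Since $|W'_{ik}|=|W'_{ki}|$, all entries of $W'$ are $O(\|P_W\|)$.

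In case (div) all the $\CA_c$ are equal to one module $\CA$. Let $a,a'\in\CA$. Expanding $Q_c(a+a')$ and $Q_c(a+\gamma a')$, and using $\gamma\neq\gamma^\iota$, we see that $a'^*J\Delta(N_c)a\in\CM$. By Lemma \ref{span}, we can choose $a$ and $a'$ in a fixed basis of $\CA$ so that $W'=aWa'^*J$ satisfies $\|W'\|\gg\|W\|$. We may suppose $\|W'\|=|X|^{-\nu}$ with $\nu\geq0$. Apply Lemma \ref{sl2} to the reduction of $X^\nu W'$ modulo $X$. For the resulting cusp $c$, the polynomial $\det(1+\theta X^\nu W'\Delta(N_c))$ has a unit coefficient in some positive degree. Therefore
$$
P_W(\theta\,a'^*J\Delta(N_c)a)=\det(1+\theta W'\Delta(N_c))
$$
has a coefficient of absolute value at least $\|W'\|$.
\end{proof}

\subsection{Random Frobenius matrices}\label{random}
For a positive integer $R$, call $S\in M_s(\CD((X)))$ {\it $R$-singular} if $\|S\xi\|\leq|X|^R$ for some $\xi$ with $\|\xi\|=1$. This property is unchanged by adding a matrix of norm at most $|X|^R$. It fails if $S$ is invertible and $\|S^{-1}\|<|X|^{-R}$.

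Given constants $u_{c,i}\in\BF_p^\times$ for $c\in\CC$ and $1\leq i\leq r$, define
$$
\Phi:\prod_{c\in\CC}\CA_c^{\,r}\to\CM,\qquad\Phi(\mathbf a)=\sum_{c,i}u_{c,i}\,Q_c(a_{c,i}).
$$

\begin{prop}\label{random prop}
There is a function $\eta(R)$ tending to $0$ as $R\to\infty$ with the following property. For all choices of the $u_{c,i}$ and all $S_0\in M_s(\CD((X)))$, Hermitian in case {\rm(cyc)}, the set of $\mathbf a$ such that $S_0+\Phi(\mathbf a)$ is $R$-singular has measure at most $\eta(R)$.
\end{prop}

\begin{proof}
We may fix the $u_{c,i}$. Adding a scalar in $\Omega_0\cap X^R\Omega$, we may assume that $S_0$ is invertible. Then $P(S)=\det(S_0+S)$ is a non-zero polynomial on $\CM$, of bounded degree, with coefficients in $Z((X))$. Suppose $P(\Phi(\mathbf a))\neq0$ and put $W=(S_0+\Phi(\mathbf a))^{-1}$. Then $P(\Phi(\mathbf a)+S)=P(\Phi(\mathbf a))P_W(S)$. Translation by an integral point preserves the norm of $P$, so Lemma \ref{det lem} gives
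$$
\|W\|\ll\|P\|/|P(\Phi(\mathbf a))|.
$$
It remains to show that the measure of $\{\mathbf a:|P(\Phi(\mathbf a))|\leq|X|^k\|P\|\}$ tends to $0$ as $k\to\infty$, uniformly over non-zero polynomials $P$ of bounded degree.

Applying a suitable $\BF_p$-linear map $Z\to\BF_p$ to the coefficients of $P$ preserves $\|P\|$ and does not increase the absolute value of any value of $P$ on $\CM$. So we may assume that $P$ has coefficients in $\CF$ and norm $1$. Such $P$ form a compact set. The measure in question is a locally constant function of $P$ that decreases with $k$, so by Dini's theorem it suffices to treat one $P$.

Now $P\circ\Phi$ is a polynomial in $\Omega_0$-linear coordinates on $\prod\CA_c^{\,r}$, and we claim that it is non-zero. Choose a basis of $\CM$ of the form $Q_{c_1}(a_1),\dots,Q_{c_r}(a_r)$. Then the image of $\Phi$ contains $\sum_iu_{c_i,i}\theta_i^2Q_{c_i}(a_i)$ for all $\theta_i\in\Omega_0$, so it is Zariski dense. This proves the claim, and so the zero set of $P\circ\Phi$ has measure zero.
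\end{proof}

\section{Deep primes}

Let $V\geq2$ be a constant and let $B\to\infty$. Put
$$
\CL=\log\log B,\qquad B_0=B^{1/\CL},\qquad\lambda=\CL/p^n,
$$
where $n$ is chosen so that $V\leq\lambda<pV$. Thus $n\to\infty$. A contact prime is {\it deep} if its depth is at least $n$. It is {\it small} if it has degree one over $\BQ$ and norm at most $B_0$. Terms $o(1)$ may depend on $V$ and on a fixed integer $R$. Implied constants depend on neither unless this is indicated.

\subsection{Chebotarev estimates}
If $\fkq$ is deep, then $(\Nm\fkq)^{p-1}\equiv1\pmod{p^{n+1}}$. In particular, the least norm of a deep prime tends to infinity. The Brun--Titchmarsh inequality, and the convergence of $\sum1/\Nm\fkq$ over primes of higher degree, then give the following bounds for sums over deep primes:
\begin{equation}\label{BT}
\sum_{\log\Nm\fkq\leq p^{4n}}\frac1{\Nm\fkq}=o(1),\qquad
\sum_{\fkq\text{ small}}\frac1{\Nm\fkq}\ll\lambda,\qquad
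\sum_{\substack{\fkq\text{ not small}\\ \Nm\fkq\leq B^{O(1)}}}\frac1{\Nm\fkq}=o(1).
\end{equation}
For the last, note that the primes of degree one contribute $O(p^{-n}\log\CL)$.

\begin{lem}\label{Cheb}
Fix $c$ and $R$, and let $\mathcal U$ be a $\pm\Gamma$-stable subset of the image of $\CA_c$ modulo $X^R$, of measure $\mathrm{vol}(\mathcal U)$. Sum over the small active contact primes $(c,\fkq)$ of depth exactly $n$. For large $B$ every $a(\fkq)$ lies in this image modulo $X^R$, and
$$
\sum_{a(\fkq)\in\mathcal U}\frac1{\Nm\fkq}=\frac{1-1/p}{\#\epsilon_c(G_{K_c})}\,\lambda\,\mathrm{vol}(\mathcal U)+o(1).
$$
\end{lem}

\begin{proof}
For large $n$, the restriction of $a_c$ modulo $X^R$ to $\ker\epsilon_c\cap G_{K_n}$ is a homomorphism. By compactness it has the same image as $\CA_c$. Together with $\kappa$ it maps this group onto the product of that image with $\Gamma^{p^n}/\Gamma^{p^{n+1}}$. So the primes in the sum form a Chebotarev set for $K_c$ whose density is the stated main term divided by $\CL$. The set is defined by the field $LK_{n+1}$, for a fixed Galois extension $L/\BQ$ containing $K_c$.

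This field is Galois over $\BQ$, and its degree and root discriminant are $O_R(p^n)$. We apply the effective Chebotarev theorem and Stark's bound for the exceptional zero \cite[Thms.~1.3 and 1.4]{LO}. They show that the number of primes of norm at most $x$ in a conjugacy class is $1+o(1)$ times its density times $\mathrm{Li}(x)$, uniformly for $\log x\geq p^{4n}$. Since $\log\log B_0-4n\log p\sim\CL$, the lemma follows by partial summation and \eqref{BT}.
\end{proof}

\subsection{Deep prime factors}\label{factors}
Choose $(u,v)$ uniformly among the elements of $\CO_K^2$ whose coordinates in a fixed $\BZ$-basis are at most $B$ in absolute value, and put $t=u/v$. We ignore the event, of probability $o(1)$, that $t$ is infinite, a cusp, or a point with complex multiplication.

Let $\fkq_1,\dots,\fkq_k$ be a bounded number of small contact primes above distinct primes of $K$. The conditions $\fkq_i\mid u-c_iv$ define a sublattice of index $\prod\Nm\fkq_i=B^{o(1)}$, so
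\begin{equation}\label{indep}
\mathrm{Prob}(\fkq_i\mid u-c_iv\text{ for all }i)=(1+o(1))\prod_i\Nm\fkq_i^{-1}.
\end{equation}
This also holds for two distinct contact primes above the same $\fkl$, since the conditions then say that $\fkl$ divides $u$ and $v$.

\begin{lem}\label{factor lem}
With probability $1-O(1/V)-o(1)$ the following hold.
\begin{itemize}
\item[\rm (i)] Every deep contact prime that $t$ meets is small and has $\ord_\fkq(t-c)=1$.
\item[\rm (ii)] There are at most $V^2$ such primes.
\item[\rm (iii)] For each $c\in\CC$, at least $r$ of them belong to $c$, are active, and have depth exactly~$n$.
\end{itemize}
\end{lem}

\begin{proof}
If $t$ meets $\fkq$, then $\fkq$ divides the non-zero integer $u-cv$ of $K_c$, which has coordinates $O(B)$. Let $d=[K_c:\BQ]$. The shortest non-zero vector of the lattice $\fkq$ has length $\gg(\Nm\fkq)^{1/d}$. Hence $\fkq$ has $O(B^d/\Nm\fkq)$ non-zero elements with coordinates $O(B)$, and none unless $\Nm\fkq\ll B^d$. By Hypothesis $\diamondsuit$, $u-cv$ takes any given value with probability $O(B^{-d})$. So $t$ meets $\fkq$ with probability $O(1/\Nm\fkq)$, however large $\fkq$ is.

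By \eqref{BT}, the probability that $t$ meets a deep prime that is not small is $o(1)$. For a small deep prime $\fkq$ above $\fkl$, the probability that $\fkq^2\mid u-cv$ or that $\fkl$ divides both $u$ and $v$ is $O(\Nm\fkq^{-2})$, and these add up to $o(1)$. Outside these events (i) holds, and $t$ meets a small deep prime $\fkq$ if and only if $\fkq\mid u-cv$.

Part (ii) follows from \eqref{BT} and Markov's inequality. For (iii), count the small active primes of depth $n$ that divide $u-cv$. By Lemma \ref{Cheb} and \eqref{indep}, this count has mean $\asymp\lambda$ and variance $O(\lambda)+o(1)$. Now apply Chebyshev's inequality.
\end{proof}

\section{The main result}

\begin{thm}\label{main thm}
Suppose that
\begin{itemize}
\item[\rm (a)] $Y/K$ is a family of type {\rm(I)} or {\rm(II)};
\item[\rm (b)] Hypothesis $\diamondsuit$ holds;
\item[\rm (c)] $\CK$ is as in case {\rm(cyc)} or case {\rm(div)}.
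\end{itemize}
Then $\fkS(E_t/\CK)=0$, and hence \eqref{conj} holds, for $100\%$ of $t\in Y(K)$.
\end{thm}

\begin{proof}
We first show that $\fkS(E_t/\CK)\neq0$ has probability tending to $0$ for $t=u/v$ as in \ref{factors}. As in \ref{residual}, we may restrict this event to one of the finitely many collections $(M_v^-)$.

Fix $V$ and $R$. Suppose that the event occurs and that the conclusions of Lemma \ref{factor lem} hold. Multiply the matrix in Proposition \ref{rec prop} by $(\gamma^{p^n}-1)/(\gamma^{p^n}+1)$, which has absolute value $|X|^{p^n}$. We find that
$$
S=\sum_\fkq w_\fkq Q_c(a(\fkq)),\qquad
w_\fkq=m_\fkq\cdot\frac{\gamma^{p^n}-1}{\gamma^{p^n}+1}\cdot\frac{\kappa(\varphi_\fkq)+1}{\kappa(\varphi_\fkq)-1},
$$
is $(p^n-p^{n-1})$-singular, and hence $R$-singular once $B$ is large. Each $w_\fkq$ is fixed by $\iota$, so in case (cyc) each summand is Hermitian. If $\fkq$ has depth exactly $n$, then $w_\fkq$ is congruent modulo $X^{p^n}$ to an element of $\BF_p^\times$.

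Among the primes in the sum, select $r$ primes $\fkq_{c,i}$ of depth $n$ for each $c$. Let $D$ be the set of the others, and let $S_0$ be their contribution to $S$. Then
\begin{equation}\label{singular}
S_0+\sum_{c,i}u_{c,i}\,Q_c(a(\fkq_{c,i}))\ \text{ is $R$-singular}
\end{equation}
for some $u_{c,i}\in\BF_p^\times$. The matrix $S_0$ is determined by $D$ and the constants $(m_\fkq)_{\fkq\in D}$.

We bound the probability by summing \eqref{indep} over all possible data. First fix $D$, $(m_\fkq)_{\fkq\in D}$, and $(u_{c,i})$. Condition \eqref{singular} depends only on the $\pm\Gamma$-orbits of the $a(\fkq_{c,i})$ modulo $X^R$. By Lemma \ref{Cheb}, applied to each of the finitely many orbits, and Proposition \ref{random prop},
$$
\sum_{(\fkq_{c,i})\text{ satisfying }\eqref{singular}}\ \prod_{c,i}\Nm\fkq_{c,i}^{-1}\ \ll_V\ \eta(R)+o(1),
$$
uniformly in $S_0$. Next, $D$ consists of at most $V^2$ small deep primes. So there are $O_V(1)$ choices for the constants, and $\sum_D\prod_{\fkq\in D}\Nm\fkq^{-1}\ll_V1$ by \eqref{BT}. Altogether,
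$$
\limsup_{B\to\infty}\ \mathrm{Prob}\big(\fkS(E_t/\CK)\neq0\big)\leq O(1/V)+O_V(\eta(R)).
$$
Let $R\to\infty$ and then $V\to\infty$.

Finally, every $t\in K$ of absolute height at most $B$ can be written as $u/v$ with $u,v\in\CO_K$ having coordinates $O(B)$. So the number of such $t$ with $\fkS(E_t/\CK)\neq0$ is $o(B^{2[K:\BQ]})$. By Schanuel's theorem \cite{Sc} the total number is $\gg B^{2[K:\BQ]}$. The assertion about \eqref{conj} is Proposition \ref{standard}(i).
\end{proof}

\section{The theorems of the Introduction}

\subsection{Proof of Theorem \ref{thm Mazur}}
It suffices to check Hypothesis $\diamondsuit$. In case (a) the family has type (I), and its four cusps correspond equivariantly to the four lines in $E_0[3]$. The Galois group preserves a pair of these lines, and hence also the complementary pair. In cases (b) and (c) the family has type (II), and its cusps are defined over $K\cdot\BQ(\mu_p)^+$. This field has degree at most two over $K$ in case (b) and equals $K$ in case (c).

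\subsection{Proof of Corollary \ref{cor MW}}
The points $t$ at which $E_t$ has good ordinary reduction above $p$ are those in an open subset of $\prod_{v\mid p}Y(K_v)$. The Selmer group is cotorsion for all of them outside a set of density zero. Cotorsion implies that $E_t(K_\infty)$ is finitely generated \cite[\S1]{Gr}. If the open set is non-empty, its $K$-points have positive lower density, and so give infinitely many $j$-invariants. (In case (a) the corollary is to be read under this proviso, which holds if $E_0$ is ordinary above $3$, for example if $E_0=X_0(19)$.) In cases (b) and (c) the open set contains $X_1(11)$ and the curve of conductor $26$ with a point of order $7$, respectively.

\subsection{Proof of Theorem \ref{thm Harris}}
The curves $X_0(19)$ for $p=3$ and $X_0(11)$ for $p=5$ have $p$-torsion isomorphic to $\BZ/p\BZ\oplus\mu_p$, which is a trivial module over $K$. So for each value of the Weil pairing the family has type (I) with trivial $M$. All its cusps are $K$-rational, and Theorem \ref{main thm} applies in case (div).

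\end{document}
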